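\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbf C}\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\PP}{\mathbf P}\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\FM}{\mathfrak M}\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
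\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\Db}{D^{\mathrm b}}\newcommand{\HH}{\mathrm{HH}}
\newcommand{\pr}{\mathrm{pr}}\newcommand{\sgn}{\mathrm{sgn}}\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\Fl}{Fl}

\title{Categorical $\chi$-independence for K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a K3 surface and let $v$ be a Mukai vector of positive square, possibly divisible. We prove that the reduced quasi-BPS category of $v$, in any weight coprime to $v$, is deformation equivalent to the derived category of the Hilbert scheme of $v^2/2+1$ points on $S$. This settles a conjecture of P\u{a}durariu--Toda for all vectors of positive square. Thus the singular moduli spaces of O'Grady and Kaledin--Lehn--Sorger have twisted categorical resolutions of $K3^{[n]}$ deformation type. For the proof, we show that Arinkin's Poincar\'e sheaf defines functors to relative Hilbert schemes which are fully faithful in an arbitrarily large range of degrees. This holds over the whole linear system, including its non-reduced members. We then smooth the relative Hilbert scheme to a projective bundle over a hyperk\"ahler manifold, and show that the quasi-BPS category deforms with it.
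\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background}
The BPS cohomology of a singular symplectic moduli space behaves like the cohomology of a smooth one. Davison and Hennecart \cite{DH} prove that for preprojective algebras it is generated by tautological classes, extending the theorem of McGerty--Nevins \cite{MN}. Their proof compares it with the cohomology of a smooth quiver variety of larger dimension. For one-dimensional sheaves on symplectic surfaces, tautological generation and $\chi$-independence are proved in \cite{DHKSV}. On a K3 surface, the BPS invariant of any Mukai vector is, up to sign, the Euler characteristic of a Hilbert scheme of points \cite{MT}.

One would like to explain these facts by a smooth symplectic object of the right dimension. In general there is no such resolution among varieties. Write $v=dv_0$ with $v_0$ primitive, and suppose that $v_0^2>0$ and $d\geq2$. The moduli space of semistable sheaves of class $v$ has a symplectic resolution only in O'Grady's case $d=v_0^2=2$ \cite{OG,KLS}, and that resolution is not of $K3^{[n]}$ type.

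P\u{a}durariu and Toda \cite{PT} proposed a noncommutative replacement, the \emph{reduced quasi-BPS category} $\TT_S(v)_w$. It is a semiorthogonal summand of the weight $w$ part of the derived category of the moduli stack. They prove that it is smooth and proper when $\gcd(w,d)=1$. They conjecture that it is then deformation equivalent to the derived category of a Hilbert scheme of points, and view this as a categorical form of $\chi$-independence \cite[Conjecture~1.4]{PT}. They verify the conjecture for $v_0^2=-2$, and for $v_0^2=0$ they reduce it to a statement about commuting matrices. For $v_0^2>0$ and $d\geq 2$ we know of no earlier case.

A related conjecture of Toda \cite{TodaS} predicts a Dolbeault Langlands duality for Beauville--Mukai systems. It holds over integral curves by Arinkin's theorem \cite{Ar}. Its analogue for Higgs bundles has been extended to larger loci of reduced curves \cite{TodaGL2,TodaA}. For divisible $v$, however, the linear system always contains non-reduced curves.

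\subsection{Main results}
We say that two smooth and proper dg categories are \emph{deformation equivalent} if they are joined by a chain of smooth and proper families over connected complex varieties. Throughout, $S$ is a complex projective K3 surface, $v=dv_0$ with $v_0$ primitive and $v_0^2>0$, and
\[
 n=v^2/2+1 .
\]

\begin{theorem}\label{thm:main}
For every $v$-generic stability condition in the distinguished component, and every integer $w$ coprime to $d$, the reduced quasi-BPS category $\TT_S(v)_w$ is deformation equivalent to $\Db(S^{[n]})$.
\end{theorem}

This is \cite[Conjecture~1.4]{PT} for all $g\geq2$, in the notation of that paper. We do not treat isotropic vectors. As an example, O'Grady's singular tenfold has a geometric resolution of type OG10 and a twisted categorical resolution of type $K3^{[5]}$.

The weight conditions which define $\TT_S(v)_w$ do not enter the proof. We deduce Theorem~\ref{thm:main} from the following rigidity statement.

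\begin{theorem}\label{thm:rigid}
Suppose that $v$ has positive rank, and let $\FM$ be the stack of Gieseker semistable sheaves of class $v$ for a $v$-generic polarisation. Let $\gcd(w,d)=1$. Every smooth and proper thick subcategory of $\Db(\FM)_w$ with nonzero Hochschild homology is deformation equivalent to $\Db(S^{[n]})$.
\end{theorem}

\begin{corollary}\label{cor:HH}
In the situation of Theorem~\ref{thm:main}, we have $\HH_i(\TT_S(v)_w)\cong\HH_i(S^{[n]})$ for all $i$. In any semiorthogonal decomposition of $\TT_S(v)_w$, exactly one component has nonzero Hochschild homology.
\end{corollary}

These three statements are proved in \S\ref{ss:proofs}.

\subsection{The Poincar\'e sheaf on non-reduced curves}
Let $v=(0,L,\chi)$. Let $\cC\to B=|L|$ be the universal curve and put $\cH=\Hilb^k(\cC/B)$. Let $\cI$ be the ideal of the universal subscheme in $\cH\times_B\cC$, and set
\begin{equation}\label{eq:W}
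 \cW=\pr_{\cH*}\bigl(\cI\otimes\cO(\cC)\bigr)\in\Perf(\cH).
\end{equation}
The $k$th box power of the tautological sheaf gives Arinkin's kernel. From it we obtain functors $\Phi_j\colon\Db(\FM)_w\to\Db(\cH)$, where $k$ grows linearly with $j$. The hypotheses and definitions are in \S\ref{ss:functors}.

\begin{theorem}\label{thm:ff}
Let $E,E'\in\Db(\FM)_w$ and $N\in\Z$. For $j\gg0$ and all $i\leq N$,
\[
 \Phi_j\colon\Ext^i_{\FM}(E,E')\xrightarrow{\ \sim\ }\Ext^i_{\cH}(\Phi_jE,\Phi_jE'),
 \qquad
 \Ext^i_{\cH}(\Phi_jE,\Phi_jE'\otimes\cW)=0 .
\]
\end{theorem}

\subsection{Strategy of the proof}
After a deformation and a Fourier--Mukai transform, we may assume that $v=(0,L,\chi)$. The scheme $\cH$ parametrises maps $L^{-1}\to I_Z$, and the cokernel of such a map is often unstable. We pass to a generic Fourier--Mukai partner of $S$ and deform it so that no destabilising class stays algebraic. Then $\cH$ deforms to a projective bundle $P\to X$ over the moduli space $X$ of cokernels. The coprimality of $w$ and $d$ makes the class of the cokernel primitive, so $X$ is a manifold of $K3^{[n]}$ type.

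A smooth category detects only a bounded range of degrees. The first half of Theorem~\ref{thm:ff} therefore suffices to deform $\TT_S(v)_w$ together with $\cH$. On $P$, the complex $\cW[1]$ is the Euler extension. The second half of the theorem then forces the deformed objects to come from $X$. Finally, a twisted derived category of $X$ has no proper nonzero admissible subcategory, which identifies the deformed category.

Several ideas come from earlier work. The kernel and the method of Cohen--Macaulay extension are Arinkin's \cite{Ar}; see also \cite{Li} for non-reduced curves. The compatibility of Hecke and Wilson operators is central in \cite{TodaGL2,TodaA}. Krug \cite{Kr} uses box powers to embed derived categories of smooth moduli spaces. The projective bundles are those of Markman's Brill--Noether theory \cite{Mar}, used categorically in \cite{ADM}. The transversal family in \S\ref{ss:transversal} follows Kool--Thomas \cite{KT}. Section~\ref{sec:def} is a variant, for singular ambient spaces and approximate embeddings, of the deformation theorem for semiorthogonal decompositions \cite{BOR}.

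\subsection{Contents of the paper}
Section~\ref{sec:prelim} states the results that we quote. Section~\ref{sec:arinkin} proves a Hecke property of Arinkin's sheaf for arbitrary curves on a surface, and Section~\ref{sec:ff} deduces Theorem~\ref{thm:ff}. Sections~\ref{sec:def} and~\ref{sec:smoothing} construct the deformations of the category and of $\cH$. Section~\ref{sec:proof} combines them.

\section{Moduli stacks and quasi-BPS categories}\label{sec:prelim}
\subsection{Families of categories}
Functors are derived. Categories are pretriangulated and idempotent complete dg categories, unless we say otherwise. We write $D^{\leq a}$ and $D^{>a}$ for the complexes with cohomology in the indicated degrees.

A smooth and proper dg algebra is homotopically of finite presentation \cite{TV}. If it is defined over a filtered colimit of rings, it descends to one of them \cite{Toen}. Over a $\Q$-algebra, its Hochschild homology groups are finitely generated projective modules \cite[Theorem~1.3]{Mat}. In particular, their ranks are invariant under deformation equivalence.

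\begin{lemma}\label{lem:twisted}
If $X$ is projective of $K3^{[n]}$ type and $\alpha\in\mathrm{Br}(X)$, then $\Db(X,\alpha)$ is deformation equivalent to $\Db(S^{[n]})$.
\end{lemma}
\begin{proof}
Since $H^3(X,\Z)=0$, the class $\alpha$ comes from the reduction modulo some $r$ of a class $b\in H^2(X,\Z)$. It extends over an \'etale neighbourhood of $X$ in a versal polarised family. The directions of the vectors $b+rx$, with $x\in H^2(X,\Z)$, are dense. Hence one of these vectors is of type $(1,1)$ on some fibre, and there the Brauer class vanishes. Finally, two projective manifolds of $K3^{[n]}$ type are joined by a chain of smooth and proper algebraic families; see \cite{Sol}.
\end{proof}

\subsection{Stability conditions}
Let $\Gamma_S$ be the algebraic Mukai lattice. All stability conditions lie in Bridgeland's distinguished component. We call $\sigma$ \emph{$v$-generic} if the stable factors of every semistable object of class $v$ have classes in $\Q v$. We use the following facts.
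\begin{enumerate}[(S1)]
\item A central charge has the form $Z=(\Omega,-)$, where the real and imaginary parts of $\Omega$ span a positive plane. A path of such central charges, none of which kills a $(-2)$-class, lifts to a path of stability conditions. The class $a$ of a stable object satisfies $a^2\geq-2$. For $\Omega$ in a compact set, only finitely many classes with $a^2\geq-2$ satisfy a given bound on $|Z(a)|$. The moduli stack of class $v$ is constant along paths of $v$-generic stability conditions \cite{Bri}.
\item Fix a class of rank zero and positive degree, or of positive rank and slope greater than $\beta\cdot\omega$. For $t\gg0$, the $\sigma_{t\omega,\beta}$-semistable objects of this class are the $\beta$-twisted Gieseker semistable sheaves \cite[\S14]{Bri}, \cite[\S6]{TodaK3}.
\item If $u$ is primitive with $u^2=2m-2>0$ and $\sigma$ is $u$-generic, then $M_\sigma(u)$ is projective of $K3^{[m]}$ type. If $e^2=0$, $(e,\Gamma_S)=\Z$ and $\sigma$ is $e$-generic, then $S'=M_\sigma(e)$ is a K3 surface. In this case there is an equivalence $\Db(S)\simeq\Db(S')$ taking $e$ to the class of a point, and taking $\sigma$ to a geometric condition $\sigma_{\omega,\beta}$ up to the action of $\widetilde{\mathrm{GL}}{}_2^+(\mathbf R)$ \cite[Theorem~1.3 and \S\S6--7]{BM}.
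\item Let $\cS\to T$ be a smooth projective family of K3 surfaces. Let $\beta$ be a relative rational divisor class and let $\omega$ be a real multiple of a relative polarisation. Suppose that $\sigma_{\omega,\beta}$ is a geometric stability condition over $0\in T$. After shrinking $T$, it is a stability condition over $T$ in the sense of \cite{BLMNPS}. Thus stability and semistability are open, and the relative moduli stacks have good moduli spaces proper over $T$ \cite[Theorem~1.4]{BLMNPS}.
\end{enumerate}
For large $\omega$, statement (S4) is \cite[Theorem~1.3]{BLMNPS}. In general one deforms along $\sigma_{t\omega,\beta}$, $t\geq1$, using \cite[Theorem~1.2]{BLMNPS}. One first removes the Noether--Lefschetz loci on which one of these central charges kills a $(-2)$-class. There are finitely many such loci, and they miss $0$.

\subsection{Quasi-BPS categories}
Let $\FM$ be the classical stack of $\sigma$-semistable objects of class $v$, with $\sigma$ generic. Its good moduli space $M$ is projective of dimension $2n$. Scalar automorphisms give a decomposition $\Db(\FM)=\bigoplus_w\Db(\FM)_w$. The \emph{reduced} derived moduli stack is the base change of the derived moduli stack, along the determinant, from the derived Picard stack to the classical one.

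\begin{theorem}[{P\u{a}durariu--Toda, \cite[\S1.2]{PT}}]\label{thm:PT}
The reduced derived stack equals $\FM$. The category $\TT_S(v)_w$ is a component of a semiorthogonal decomposition of $\Db(\FM)_w$. The other components are Hall products, and so are supported on the strictly semistable locus. If $\gcd(w,d)=1$, then $\TT_S(v)_w$ is smooth and proper, and is independent of the generic stability condition up to equivalence.
\end{theorem}

The first assertion rests on \cite{KLS}. It implies that $\FM$ is a local complete intersection.

\section{Arinkin's sheaf and Hecke modifications}\label{sec:arinkin}
In this section only, $S$ is any smooth quasi-projective surface.

\subsection{The sheaf}
Let $S^{[k]}\xleftarrow{q}\widetilde Y_k\xrightarrow{p}S^k$ be the isospectral Hilbert scheme. By \cite{Hai}, the map $q$ is finite flat, and $\widetilde Y_k$ is Gorenstein with $\omega_p=q^*(\det\cO^{[k]})^{-1}\otimes\sgn$. The inverse of the equivalence $p_*q^*$ of \cite{BKR} is therefore
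\[
 \Psi_k=(q_*p^*(-))^{\sgn}\otimes(\det\cO^{[k]})^{-1}\colon\Db([S^k/\mathfrak S_k])\xrightarrow{\ \sim\ }\Db(S^{[k]}).
\]
For the nested Hilbert scheme $S^{[l]}\times S\xleftarrow{f_-}S^{[l,l+1]}\xrightarrow{f_+}S^{[l+1]}$ we have
\begin{equation}\label{eq:nested}
 f_{-*}f_+^*\circ\Psi_{l+1}\cong(\Psi_l\boxtimes\id_S)\circ\mathrm{Res}^{\mathfrak S_{l+1}}_{\mathfrak S_l}.
\end{equation}
Indeed, $\widetilde Y_l\times_{S^{[l]}}S^{[l,l+1]}$ is the nested isospectral scheme, and its structure sheaf pushes forward to that of $\widetilde Y_{l+1}$ \cite[\S3]{Hai}. This gives the corresponding identity for the inverse functors.

By a \emph{family} over a classical stack $T$ of finite type we mean a $T$-flat coherent sheaf $F$ on $S\times T$ with pure one-dimensional fibres. Locally $F$ is the cokernel of a square matrix, whose determinant defines a relative divisor $\cC\subset S\times T$. Put $\cH_T=\Hilb^k(\cC/T)$. Let $\cZ\subset\cH_T\times_T\cC$ be the universal subscheme and $\cI$ its ideal. Define
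\[
 \cP_F=\Psi_k(F^{\boxtimes k})\in\Perf(S^{[k]}\times T).
\]
This formula commutes with base change, and it also makes sense over a derived base.

The punctual Hilbert scheme of length $l$ has dimension $l-1$. Hence the length $k$ subschemes supported on a given curve form a set of dimension $k$. Those which moreover contain a given point form a set of smaller dimension. In particular, $\cH_T\to T$ is a flat local complete intersection of relative dimension $k$.

\subsection{Matrix families}
Let $U\subset S$ be an affine open. Let $\Xi\subset\cO(U)$ be a finite-dimensional subspace which surjects onto $\cO_W$ for all subschemes $W$ of length at most a large fixed number. The \emph{matrix family} is the cokernel of the universal matrix over
\[
 T=\{\mathsf M\in\mathrm{Mat}_e(\Xi):\det\mathsf M\neq0\}.
\]
Near any finite subset of $S$, every family over a local Artinian base is pulled back from a matrix family.

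In a matrix family, being singular at one given point is a condition of codimension $3$ on the curve. Being singular at two given points has codimension $6$. So the general curve is smooth, and non-reduced curves occur in codimension at least $2$. The dimension count above now gives:
\begin{equation}\label{eq:codim}
\parbox{0.82\textwidth}{in a fibre product over $T$ of relative Hilbert schemes of $\cC$, the locus where one of the subschemes meets a singular point of the curve has codimension at least $2$.}
\end{equation}

\begin{lemma}[{cf.\ \cite{Ar,Li}}]\label{lem:sheaf}
The complex $\cP_F$ is a $T$-flat coherent sheaf on $\cH_T$ with Cohen--Macaulay fibres. Near subschemes along which $F$ is invertible on $\cC$, it is the norm of $F|_{\cZ}$.
\end{lemma}
\begin{proof}
For $t\in T$, the complex $p^*F_t^{\boxtimes k}$ is a complex of vector bundles in degrees $[-k,0]$. It is exact outside codimension $k$ on the Cohen--Macaulay scheme $\widetilde Y_k$. It is therefore a Cohen--Macaulay sheaf, and $\cP_F$ is a flat sheaf.

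Suppose $F=\cO/(f)$. The sheaf $q_*\cO$ is a quotient of $(\cO^{[k]})^{\otimes k}$, with sign part $\det\cO^{[k]}$. Thus $\cP_F\otimes\det\cO^{[k]}$ is the quotient of $\det\cO^{[k]}$ by the elements $fa_1\wedge a_2\wedge\dots\wedge a_k$. This says that $\cP_F=\cO_{\cH_T}$. Multiplication by a function $h$ on $F$ induces multiplication by $\prod_i h(x_i)$, which is the norm of $h$. This proves the last assertion.

It remains to show that the ideal of $\cH_T$ kills $\cP_F$. We may check this over Artinian bases, hence for matrix families. There $\cP_F$ is flat over an integral base, and the general curve is smooth. So the previous paragraph applies.
\end{proof}

Take $e=1$, and let $T_l=\{(W,f)\in U^{[l]}\times(\Xi\setminus0):f\in I_W\}$. This variety is smooth over $U^{[l]}$. It carries the family of ideals $I_{W/C}\subset\cO_C$, where $C=\{f=0\}$.

\begin{lemma}\label{lem:sym}
On $T_k\times_\Xi T_l=\{(Z,W,f)\}$ we have $\Psi_k(I_{W/C}^{\boxtimes k})\cong\Psi_l(I_{Z/C}^{\boxtimes l})$.
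\end{lemma}
\begin{proof}
Both sides are maximal Cohen--Macaulay sheaves. By \eqref{eq:codim}, it suffices to compare them where $C$ is smooth along $Z\cup W$. There, by Lemma~\ref{lem:sheaf}, the inclusions of the two ideals into $\cO_C$ identify both sheaves with the zeroth Fitting ideal of $\cO_{Z\cap W}$.
\end{proof}

\subsection{Hecke modifications}
Let $\varpi\colon\Fl_r(F)\to S^r\times T$ be the iterated derived projectivisation of $F$. It parametrises chains $F\supset F^{(1)}\supset\dots\supset F^{(r)}$ with quotients of length one. The map $\varpi$ is projective and quasi-smooth. Write $\cC^r$ for the fibre power over $T$.

\begin{proposition}\label{prop:hecke}
We have $\varpi_*\cO=\cO_{\cC^r}$. The map $\varpi_*\cP_{F^{(r)}}\to\cP_F\otimes\varpi_*\cO$ identifies its source with the subsheaf $\cP_F\otimes_{\cO_{\cH_T}}\cI^{\boxtimes r}$.
\end{proposition}
\begin{proof}
\emph{Reductions.} The subsheaf in question and the quotient by it are flat over $T$. So the statement is stable under base change, and may be checked over Artinian bases. We may therefore take a matrix family. Then $\Fl_1(F)$ is a smooth variety, and $F^{(1)}$ is a family on it with the same curve $\cC$. We have $\Fl_r(F)=\Fl_{r-1}(F^{(1)})$. By induction and the projection formula, it is enough to treat $r=1$. The Koszul resolution gives $\varpi_*\cO=\cO_\cC$.

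Put $K=\varpi_*\cP_{F^{(1)}}$. It is supported on $\cH_T\times_T\cC$, which has codimension $k+1$ in the smooth variety $U^{[k]}\times U\times T$. We claim that
\begin{equation}\label{eq:ampl}
 \text{the derived fibre of $K$ at any point $(Z,x,\mathsf M)$ lies in degrees $[-k-1,0]$.}
\end{equation}
Granting this, $K$ is a Cohen--Macaulay sheaf. Where the curve is smooth along $Z\cup\{x\}$, the proposition holds by Lemma~\ref{lem:sheaf}, because the norm of a local equation of $x$ is a local equation of $\cZ$. By \eqref{eq:codim}, the map from $K$ to the Cohen--Macaulay sheaf $\cP_F\otimes\cO_\cZ$ vanishes at the generic points of $\cZ$, so it vanishes. The resulting map $K\to\cP_F\otimes\cI$ of Cohen--Macaulay sheaves is an isomorphism outside codimension $2$. Hence it is an isomorphism.

\emph{Ideal sheaves.} The fibre in \eqref{eq:ampl} depends only on $Z$, $x$ and the sheaf $\operatorname{coker}\mathsf M$. Suppose that this sheaf has the form $I_{W/C}$. We may then compute with the family over $T_l$, for which $\Fl_1=T_{l+1}\times_{U^{[l+1]}}U^{[l,l+1]}$. Lemma~\ref{lem:sym} and \eqref{eq:nested} give
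\[
 K\cong f_{-*}f_+^*\Psi_{l+1}(I_{Z/C}^{\boxtimes(l+1)})\cong\Psi_l(I_{Z/C}^{\boxtimes l})\boxtimes_{T_k}I_{Z/C}.
\]
This is a Cohen--Macaulay sheaf, of codimension $k+1$ in $U^{[k]}\times U\times T_l$. So \eqref{eq:ampl} holds.

\emph{The general case.} Shrink $U$ around $Z\cup\{x\}$ so that the ideal of $x$ is $(a,b)$. Write $\mathsf M=\mathsf M(x)+a\mathsf M_a+b\mathsf M_b$. The derived fibre of $\varpi$ is the zero locus of $\xi\mathsf M(x)$, for $\xi\in\PP^{e-1}$. It has Koszul generators $\eta$ with $d\eta=\xi\mathsf M(x)$. Resolve $\cO_x$ by the Koszul complex on generators $\epsilon_a,\epsilon_b$. The universal quotient $F\to\cO_x(1)$ is then the map of complexes with components
\[
 \xi\qquad\text{and}\qquad\eta+\epsilon_a\,\xi\mathsf M_a+\epsilon_b\,\xi\mathsf M_b .
\]
Since $q^{-1}(Z)\subset Z^k$, the derived fibre of $\cP_{F^{(1)}}$ at $Z$ depends only on the restriction of this map to $Z$. So the fibre in \eqref{eq:ampl} is unchanged if we add to $\mathsf M_a$ and $\mathsf M_b$ matrices with entries in $I_Z$. By Kleiman's transversality theorem, a general such change makes the curve $C$ smooth away from $Z\cup\{x\}$. The cokernel is then torsion-free of rank one on a reduced affine curve, so it is isomorphic to some $I_{W/C}$.
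\end{proof}

\section{Asymptotic full faithfulness}\label{sec:ff}
\subsection{The functors}\label{ss:functors}
We work in the following situation.
\begin{itemize}
\item[$(*)$] The K3 surface $S$ has Picard rank at least $2$. We have $L=H^{d}$ with $H$ primitive and ample, and $v=(0,L,\chi)$ with $d\mid\chi$. The stack $\FM$ parametrises sheaves of class $v$ which are semistable for a $v$-generic slope $(\chi-\beta\cdot c_1)/(\omega\cdot c_1)$.
\end{itemize}
Then $B=|L|\cong\PP^n$. Let $F$ be the universal sheaf. Choose $a$ so large that $F_t\otimes H^a$ has no higher cohomology, and that $\chi(K\otimes H^a)>0$ for every nonzero $K\subset F_t$ of the same slope. The line bundle $\cL=\det R\Gamma(F\otimes H^a)$ on $\FM$ has weight $\chi_0=\chi+aL\cdot H$, a positive multiple of $d$. Put
\begin{equation}\label{eq:k}
 k=j\chi_0-w,\qquad Y=S^{[k]},\qquad i\colon\cH=\Hilb^k(\cC/B)\longrightarrow Y .
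\end{equation}
Regard $\cP_F$ as a sheaf on $\cH\times_B\FM$, and define
\[
 \Phi_j(E)=\pr_{\cH*}\bigl(\cP_F\otimes\pr_\FM^*(E\otimes\cL^{-j})\bigr).
\]
This functor is linear over $B$. Since $\cP_F$ is flat over $\FM$,
\begin{equation}\label{eq:amplPhi}
 \Phi_j\bigl(D^{[b,b']}\bigr)\subset D^{[b,b'+2n]}\qquad\text{for all }j .
\end{equation}

\subsection{A transversal deformation}\label{ss:transversal}
Choose a smooth projective family $\cS\to\Delta$ over a pointed smooth curve, with central fibre $S$, along which $L$ is obstructed to first order. It exists because $S$ has an ample class which is not proportional to $L$.

The obstruction map $T_0\Delta\to H^2(\cO_S)$ is an isomorphism. So the component through $L$ of the derived Picard stack of $\cS/\Delta$ is the classical stack $\mathrm B\Gm$, lying over $0$. This has two consequences. Put $\cY=\Hilb^k(\cS/\Delta)$, and let $\tilde\imath\colon\cH\to\cY$ be the natural map.
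\begin{enumerate}[(i)]
\item By Theorem~\ref{thm:PT}, $\FM$ is an open substack of the derived stack of sheaves on the fibres of $\cS\to\Delta$.
\item On derived $\Delta$-schemes, $\cH$ represents the following data: a point $Z$ of $\cY$, a line bundle $\cN$ in this component, and a fibrewise nonzero map $\cN^{-1}\to I_Z$. Indeed, this functor is the derived zero locus of a section of $L^{[k]}\boxtimes\cO(1)$ on $Y\times B$, and $\cH$ has the expected dimension.
\end{enumerate}
The functor $\Psi_k$ is also defined relative to $\Delta$. It is an equivalence, because it is one on each fibre.

\subsection{Box powers}
The next proposition is a form of Schur--Weyl duality. The vanishing in its proof is a variant of the quantisation theorem \cite{Tel}.

\begin{proposition}\label{prop:SW}
Let $E,E'\in\Db(\FM)_w$, $N\in\Z$ and $r\geq1$. For $j\gg0$:
\begin{enumerate}[(a)]
\item the cone of $\RHom_\FM(E,E')\to\RHom_\cY(\tilde\imath_*\Phi_jE,\tilde\imath_*\Phi_jE')$ lies in $D^{>N}$;
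\item $\RHom_Y\bigl(i_*\Phi_jE,\,i_*(\Phi_jE'\otimes\cW^{\otimes r})\bigr)$ lies in $D^{>N}$.
\end{enumerate}
\end{proposition}
\begin{proof}
In case (a), put $D=\Delta$, $T=\FM$, $F'=F$ and $E''=E'$. In case (b), put $D=\{0\}$, $T=\Fl_r(F)$ and $F'=F^{(r)}$, and let $E''\in\Db(T)$ be the pullback of $E'\otimes\cO(\cC)^{\boxtimes r}$. In both cases $F'$ maps to the pullback $F_T$ of $F$. Using Proposition~\ref{prop:hecke} in case (b), the two objects in the statement are the images under $\Psi_k$ of
\[
 \pr_*(E\otimes\cL^{-j}\otimes F^{\boxtimes k})\qquad\text{and}\qquad\pr_*(E''\otimes\cL^{-j}\otimes F'^{\boxtimes k}).
\]
By adjunction, Serre duality and the K\"unneth formula, the complex of maps between them is $\RHom_T(K_j,E'')$, where
\[
 K_j=\cL^j\otimes\pr_{T*}\bigl(E\otimes\cL^{-j}\otimes\Sym^k(\mathcal E^\vee)\bigr).
\]
Here $\mathcal E=\RHom(F,F')$ is a perfect complex on the derived product $\FM\times_DT$. Let $\mathbf V=\Spec\Sym(\mathcal E^\vee)$ be the derived stack of maps $\phi\colon F\to F'$. Let $s$ and $t$ be its projections to $\FM$ and $T$, and put $\cN=s^*\cL^{-1}\otimes t^*\cL$. Since $E\otimes\cL^{-j}$ has weight $-k$,
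\[
 K_j=t_*(s^*E\otimes\cN^j).
\]
The determinant of $R\Gamma(F\otimes H^a)\to R\Gamma(F_T\otimes H^a)$ is a section $\delta$ of $\cN$. It is invertible exactly on the open substack $\mathbf V^\circ$ where $F\to F_T$ is an isomorphism. In case (b), $\mathbf V^\circ$ is empty. In case (a), $\mathbf V^\circ=\FM$ by (i), and restriction to $\mathbf V^\circ$ is the counit $K_j\to E$.

We must therefore show that the cone of $K_j\to t_*(s^*E|_{\mathbf V^\circ})$ lies in arbitrarily negative degrees for $j\gg0$. The complex $s^*E$ is bounded above with coherent cohomology, and $t_*$ has finite cohomological dimension. So it suffices to prove the following for a coherent sheaf $\cG$ on the classical truncation $V$ of $\mathbf V$:
\begin{equation}\label{eq:quant}
 t_*(\cG\otimes\cN^j)\xrightarrow{\ \sim\ }t_*(\cG|_{V^\circ})\qquad\text{for }j\gg0 .
\end{equation}

This is smooth-local on $T$, so let $T$ be a classical affine scheme. Pushforward along $g\colon V\to M\times T$ is exact. By invariant theory, $\bigoplus_{j\geq0}g_*\cN^j$ is a finitely generated algebra, and $\bigoplus_{j\geq0}g_*(\cG\otimes\cN^j)$ is a finitely generated module over it.

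We claim that for $j>0$, local sections of $g_*\cN^j$ vanish at every point $\phi\notin V^\circ$. The sheaves $F$ and $F_T$ at such a point are semistable of the same class. So $K=\ker\phi$ is nonzero of the same slope. The map $\phi$ extends to the Rees family $z^{-1}K+F[z]\subset F[z^{\pm1}]$. This gives a morphism $[\mathbf A^1/\Gm]\to V$ over a single point of $M\times T$, sending $1$ to $\phi$. The pullback of $\cN^j$ is the graded module $z^{jh}\C[z]$, where $h=\chi(K\otimes H^a)>0$. It has no invariant section, which proves the claim.

If $\delta$ kills $\cG$, the positive part of the algebra therefore acts nilpotently on the module. Then $g_*(\cG\otimes\cN^j)=0$ for $j\gg0$. For general $\cG$, apply this to the kernel and cokernel of $\delta$. We find that $\delta\colon g_*(\cG\otimes\cN^j)\to g_*(\cG\otimes\cN^{j+1})$ is an isomorphism for $j\gg0$. The colimit of these maps is $g_*(\cG|_{V^\circ})$, and \eqref{eq:quant} follows.
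\end{proof}

\subsection{A resolution of the diagonal}
\begin{proof}[Proof of Theorem~\ref{thm:ff}]
Let $\mathbf H=\cH\times_\cY\cH$ be the derived fibre product, with projections $a_1,a_2$. By (ii), it carries two maps $\cN_1^{-1}\to I_Z\leftarrow\cN_2^{-1}$. Let $\cI_2$ be the cone of the second. The first map gives a section of
\[
 \cW'=R\Gamma(\cI_2\otimes\cN_1),
\]
a perfect complex on $\mathbf H$ of Tor-amplitude $[0,1]$. A null-homotopy of this section is a factorisation of the first map through $\cN_2^{-1}$. The resulting map $\cN_1^{-1}\to\cN_2^{-1}$ is fibrewise nonzero, so it is an isomorphism. Thus the derived zero locus of the section is the diagonal $\cH\to\mathbf H$. The structure sheaf of the diagonal therefore has an exhaustive increasing Koszul filtration, with graded pieces
\[
 \Sym^r(\cW'^\vee[1])\in D^{\leq-r},\qquad r\geq0 .
\]

Put $G=\Phi_jE$ and $G'=\Phi_jE'\otimes\cW^{\otimes\varepsilon}$, where $\varepsilon\in\{0,1\}$. We obtain a filtration of $G$ with graded pieces $G_r=a_{2*}(a_1^*G\otimes\Sym^r(\cW'^\vee[1]))$. The fibres of $a_2$ have dimension at most $n$. By \eqref{eq:amplPhi}, there is an $r_0$, independent of $j$, such that the quotient of $G$ by the $r_0$th step contributes to $\RHom(G,G')$ only in degrees greater than $N+2$. The first step $G_0\to G$ is the counit $\tilde\imath^*\tilde\imath_*G\to G$.

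Let $1\leq r\leq r_0$. Since $Y\subset\cY$ is a fibre over the smooth curve $\Delta$, the complex $\cO_{\mathbf H}$ is an extension of $\cO_{\cH\times_Y\cH}$ and its shift by $1$. On $\cH\times_Y\cH$ we have $\cW'=a_1^*\cO_B(1)\otimes a_2^*\cW(-1)$. Hence $\RHom(G_r,G')$ is an extension of two shifts of
\[
 \RHom_Y\Bigl(i_*(G(-r)),\ i_*\bigl(G'(-r)\otimes\Sym^r(\cW[-1])\bigr)\Bigr).
\]
Now $\Phi_j$ is linear over $B$, and $\Sym^r(\cW[-1])$ is a summand of $\cW^{\otimes r}[-r]$. By Proposition~\ref{prop:SW}(b), this complex lies in arbitrarily high degrees for $j\gg0$.

Thus $\RHom_\cH(G,G')\to\RHom_\cY(\tilde\imath_*G,\tilde\imath_*G')$ is an isomorphism in degrees at most $N$. For $\varepsilon=0$ we conclude by Proposition~\ref{prop:SW}(a). For $\varepsilon=1$, the argument of the previous paragraph also applies to $r=0$, and gives the vanishing.
\end{proof}

\section{Deformations of smooth and proper categories}\label{sec:def}
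Let $R$ be a complete regular local $\C$-algebra with residue field $\C$. Let $\cX$ be a Gorenstein quotient stack, flat and of finite type over $R$. Assume that it has the resolution property, and a good moduli space projective over $R$. Our examples are projective schemes and relative Gieseker stacks. A subscript $0$ denotes derived restriction to the closed point.

We use the derived Nakayama lemma: if $K$ is a derived complete $R$-complex and $K_0\in D^{\leq a}$, then $K\in D^{\leq a}$. Complexes with finitely generated cohomology are derived complete, and so are their limits.

\subsection{Approximate embeddings}
\begin{definition}
A smooth and proper dg algebra $A$ over $\C$ is \emph{$c$-bounded} if $A\in D^{[-c,c]}$ and the diagonal bimodule is a summand of a finite iterated extension of bimodules $A^e[i]$ with $|i|\leq c$. A \emph{pair} $(A,E)$ on $\cX_0$ consists of a smooth and proper $A$, an object $E\in\Db(\cX_0)$ and an algebra map $A\to\REnd(E)$. The pair is \emph{$N$-faithful} if the cone $\mathsf C$ of this map lies in $D^{>N}$.
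\end{definition}

If $A$ is $c$-bounded, the resolution of the diagonal gives:
\begin{equation}\label{eq:field}
\parbox{0.82\textwidth}{the functors $\otimes_A$ and $\RHom_A$ obey the same bounds on degrees as $\otimes_\C$ and $\Hom_\C$, up to an error $c$; and $\RHom_{A^e}(A,-)$ moves degrees by at most $c$.}
\end{equation}
Moreover, the linear dual $A^*$ is a summand of an extension of modules $A[i]$ with $|i|\leq2c$. Since $Q^*=\RHom_A(Q,A^*)$ for any module $Q$,
\begin{equation}\label{eq:dual}
 \RHom_A(Q,A)\in D^{>b}\ \Longrightarrow\ Q\in D^{<2c-b}.
\end{equation}

Given a pair, put $\Phi=-\otimes_AE$. For $V$ perfect, $\RHom(V,E)$ is finite-dimensional, hence a perfect $A$-module. Its $A$-dual $\pi V$ corepresents $\RHom(V,\Phi-)$. So $\Phi$ has a left adjoint $\pi$ on $\QCoh(\cX_0)$, which preserves perfect objects. By \eqref{eq:dual}, $\pi$ maps $D^{\leq b}$ into $D^{\leq b+\mathrm{const}}$.

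Let $\mathsf L$ be the bimodule given by the fibre of the counit $\pi\Phi\to\id$. Then $\RHom_A(\mathsf L,A)=\mathsf C$. If the pair is $N$-faithful, \eqref{eq:field} and \eqref{eq:dual} give
\begin{equation}\label{eq:L}
 \RHom_{A^e}(\mathsf L,A)\in D^{>N-c},\qquad\RHom_{A^e}(A,\mathsf L)\in D^{<3c-N}.
\end{equation}

\subsection{Two finiteness lemmas}
\begin{lemma}\label{lem:coh}
Let $G\in\QCoh(\cX)$. Suppose that $G_0\in\Db(\cX_0)$, and that $\RHom(V,G)$ is perfect over $R$ for all perfect $V$. Then $G\in\Db(\cX)$, and its cohomology lies in the range of degrees of $G_0$.
\end{lemma}
\begin{proof}
Let $b$ be the top degree of $G_0$. Choose a vector bundle $V$ on $\cX$ and a surjection $V_0\to H^b(G_0)$, such that the sheaves $V_0^\vee\otimes H^i(G_0)$ have no higher cohomology. By Nakayama's lemma, the surjection lifts to a map $V[-b]\to G$. Repeat with the cone. We obtain a map from a bounded above complex of vector bundles to $G$, which is an isomorphism on $\cX_0$. For $V'$ perfect, $\RHom(V',-)$ of its cone has finitely generated cohomology and zero restriction, so it vanishes. Hence the cone is zero. The bounds on degrees hold near $\cX_0$ by Nakayama's lemma. They hold everywhere because $\cX\to\Spec R$ is closed.
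\end{proof}

An \emph{adjoint system} on $\cX$ consists of a proper $R$-linear category $\cT$ and $R$-linear functors
\[
 \Perf(\cX)\xrightarrow{\ \pi\ }\cT\xrightarrow{\ \Phi\ }\Db(\cX),
\]
with a natural isomorphism $\RHom(\pi V,Q)\cong\RHom(V,\Phi Q)$. We extend both functors by colimits.

\begin{lemma}\label{lem:perfect}
Suppose that the special fibre of an adjoint system is given by an $N$-faithful pair $(A,E)$, where $A$ is $c$-bounded and $N\geq3c$. Then every $\cT$-module $Q$ whose values are perfect over $R$ is perfect.
\end{lemma}
\begin{proof}
Let $G\in\Db(\cX)$, and let $V_i$ be the brutal truncations of a resolution of $G$ by vector bundles. The values of $\pi V_i$ are perfect over $R$. The degree bound for $\pi$ on $\cX_0$ and Nakayama's lemma show that their cohomology stabilises in each degree. So the values of $\pi G$ have finitely generated cohomology.

In particular, the fibre $\mathsf L_R$ of the counit over $R$ has derived complete values. The complex of bimodule maps from the diagonal to $\mathsf L_R$ is therefore derived complete. By \eqref{eq:L}, it lies in negative degrees. So the counit has a section, and $Q$ is a summand of $\pi\Phi Q$.

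Since $A$ is smooth, $Q_0$ is perfect. Lemma~\ref{lem:coh} shows that $G=\Phi Q$ lies in $\Db(\cX)$. Let $G_i$ be the cone of $V_i\to G$. The complex $\RHom(Q,\pi G_i)$ is derived complete, and its restriction lies in negative degrees for $i\gg0$. So the section $Q\to\pi G$ factors through $\pi V_i$, and $Q$ is a summand of $\pi V_i$.
\end{proof}

\subsection{The deformation}
\begin{proposition}\label{prop:def}
Let $(A,E)$ be an $N$-faithful pair on $\cX_0$, where $A$ is $c$-bounded and $N\geq8c+2$. It is the special fibre of an adjoint system in which $\cT$ is smooth and proper over $R$, and is generated by the image of $\pi$.
\end{proposition}
\begin{proof}
\emph{Construction.} Let $\cB$ be a semi-free $R$-linear model of $\Perf(\cX)$. Let $\cA_0$ be the dg category with the same objects and with morphisms $\RHom_A(\pi V_0,\pi V'_0)$. By \eqref{eq:L} the counit splits, so the objects $\pi V_0$ generate $\Perf(A)$. Under the resulting Morita equivalence, $\Phi$ is restriction along $\cB_0\to\cA_0$, and $\mathsf L$ is the fibre of $\cA_0\otimes_{\cB_0}\cA_0\to\cA_0$.

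Replace $\cA_0$ by a semi-free extension $\cB_0\langle x_\nu\rangle$. Its complex of derivations vanishing on $\cB_0$ computes $\RHom_{A^e}(\mathsf L,A)$. Let $\mathfrak m\subset R$ be the maximal ideal. Suppose that the differential has been lifted to $(\cB/\mathfrak m^i)\langle x_\nu\rangle$, extending that of $\cB$. Lift its values on the $x_\nu$ arbitrarily modulo $\mathfrak m^{i+1}$. The square of the lift is a closed derivation of degree $2$, vanishing on $\cB_0$, with coefficients in $\mathfrak m^i/\mathfrak m^{i+1}$. It is exact by \eqref{eq:L}, so the lift can be corrected to a differential.

In the limit we obtain a dg functor $\cB\to\cA$. The morphism complexes of $\cA$ are flat and complete, and their restrictions have finite-dimensional cohomology. So they are perfect over $R$. Put $\cT=\Perf(\cA)$, and let $\pi$ and $\Phi$ be induction and restriction. By Lemma~\ref{lem:coh}, $\Phi(\cT)\subset\Db(\cX)$.

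\emph{Smoothness.} Let $\mathbb D=R\mathcal Hom(-,\cO_\cX)$. It is a duality on $\Db(\cX)$, because $\cX$ is Gorenstein. For $V$ perfect, the $\cT$-module
\[
 Q\longmapsto\RHom(V,\mathbb D\Phi Q)=\RHom(\Phi Q,V^\vee)
\]
has perfect values. It is representable by Lemma~\ref{lem:perfect}. So $(\cT^{\mathrm{op}},\mathbb D\Phi)$ is part of an adjoint system. External products generate $\Perf(\cX\times_R\cX)$, so $(\cT\otimes_R\cT^{\mathrm{op}},\Phi\boxtimes\mathbb D\Phi)$ is part of an adjoint system on $\cX\times_R\cX$. Its special fibre is $(N-c)$-faithful, with a $2c$-bounded algebra. By Lemma~\ref{lem:perfect}, the diagonal bimodule of $\cT$ is perfect.
\end{proof}

\section{A smoothing of the relative Hilbert scheme}\label{sec:smoothing}
\begin{proposition}\label{prop:smoothing}
In the situation $(*)$, suppose that $S$ has Picard rank at least $5$, that $\gcd(k,d)=1$ and that $k>L^2$. There is a flat projective local complete intersection $\cX$ over $R=\C[[t]]$, with a perfect complex $\cW_R$, such that:
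\begin{enumerate}[(a)]
\item the special fibre of $(\cX,\cW_R)$ is $(\cH,\cW)$;
\item the geometric generic fibre is a Brauer--Severi scheme $P\to X$, with $X$ projective of $K3^{[n]}$ type;
\item $\cJ=\cW_R|_P[1]$ is the middle term of the Euler sequence $0\to\Omega_{P/X}\to\cJ\to\cO_P\to0$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. We use the Mukai vectors
\[
 s=v(L^{-1}),\qquad u=v(I_Z)=(1,0,1-k),\qquad v'=u-s=(0,L,-k-L^2/2).
\]
Since $\gcd(k,d)=1$, the vector $v'$ is primitive. So $\Lambda=\Z s\oplus\Z u$ is saturated in $\Gamma_S$. We have
\begin{equation}\label{eq:squares}
 v'^2=2n-2,\qquad(v'-s)^2=2L^2-2k-2<-2 .
\end{equation}

\subsection{Choice of the family}
By (S2), there is a small open ball $\cU$ of stability conditions for which $M_\sigma(u)=Y$ and $L^{-1}$ is stable, with phases satisfying $0<\phi(I_Z)-\phi(L^{-1})<1$. Let $\mu$ bound $|Z(s)|+|Z(u)|+|Z(v')|$ on $\cU$. By (S1), the set
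\[
 \Sigma=\{a\in\Gamma_S\setminus\Lambda:\ a^2\geq-2,\ |Z_\sigma(a)|\leq\mu\text{ for some }\sigma\in\cU\}
\]
is finite.

The group $\mathrm{SO}(\Gamma_S)$ is Zariski dense in the special orthogonal group, by Borel's density theorem. So there is a translate $\Lambda'$ of the hyperbolic plane $H^0\oplus H^4$ such that $\Lambda+\Lambda'+\Z a$ has rank $5$ for all $a\in\Sigma$. Let $e\in\Lambda'$ be primitive and isotropic. Since $\Gamma_S$ has rank at least $7$, we can choose an $e$-generic $\sigma\in\cU$, with $\Omega$ rational, such that
\[
 \Gamma'=\Gamma_S\cap\bigl(\Lambda_\Q+\Lambda'_\Q+\Q\operatorname{Re}\Omega+\Q\operatorname{Im}\Omega\bigr)
\]
is disjoint from $\Sigma$.

Apply (S3) to identify $\Db(S)$ with $\Db(S')$, where $S'=M_\sigma(e)$. After tensoring by a line bundle, $\Lambda'$ becomes $H^0\oplus H^4$. The condition $\sigma$ becomes $\sigma_{\omega,\beta}$ with $\omega,\beta\in\Gamma'_{\mathbf R}$, up to the group action. Choose a smooth projective family $\cS'\to T$ over a pointed smooth curve, with central fibre $S'$, along which $\Gamma'$ stays algebraic. We require that a very general fibre has algebraic Mukai lattice exactly $\Gamma'$. By (S4), $\sigma$ extends to stability conditions $\sigma_t$ with central charge $(\Omega,-)$. For very general $t$,
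\begin{equation}\label{eq:mass}
 \text{every $\sigma_t$-stable object with $|Z|\leq\mu$ has its class in $\Lambda$.}
\end{equation}

\subsection{The family of pairs}
We replace $T$ by an \'etale neighbourhood of $0$ whenever necessary. Relative moduli spaces of stable objects are smooth over $T$, by Mukai's theorem in families \cite[Part~VI]{BLMNPS}. Thus $L^{-1}$ extends to a family $Q_t$ of stable spherical objects. Likewise $Y$ extends to a smooth and proper relative moduli space $Y_T$. It is projective, because the ample class of \cite{BM} on $Y$ is proportional to a vector of $\Gamma'$.

Let $\cH_T\to Y_T$ parametrise an object $I$ together with a line in $\Hom(Q_t,I)$. The twisted complex $\RHom(Q,I)$ has Tor-amplitude $[0,1]$. So $\cH_T$ is projective over $T$, and is locally the zero locus of a section of a vector bundle on a smooth $T$-scheme. Its central fibre is $\cH$, which has the expected dimension. Hence $\cH_T$ is a flat local complete intersection near that fibre.

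Let $\cG$ be the cone of the universal map $Q\to I$ on $\cH_T$, and put $\cW_T=\RHom(Q,\cG)$. Its central fibre is \eqref{eq:W}. We define $(\cX,\cW_R)$ by completing at $0$. This gives (a).

\subsection{The general fibre}
\begin{lemma}\label{lem:cone}
Let $t$ be very general. Let $E_1,E_2$ be $\sigma_t$-stable objects whose classes $a_1,a_2$ form a basis of $\Lambda$. Suppose that $|Z(a_1)|+|Z(a_2)|\leq\mu$ and $0<\phi(E_2)-\phi(E_1)<1$. Then the cone $C$ of any nonzero map $E_1\to E_2$ is stable.
\end{lemma}
\begin{proof}
The phases of the stable factors of $C$ lie in $[\phi(E_2),\phi(E_1)+1]$, an interval of length less than one. So their central charges lie in the parallelogram spanned by $Z(a_2)$ and $Z(-a_1)$. By \eqref{eq:mass}, their classes are non-negative integral combinations of $a_2$ and $-a_1$, with sum $a_2-a_1$.

If $C$ is not stable, its first Harder--Narasimhan factor is therefore a stable object $C'$ of the same phase as $E_1[1]$. There is no nonzero map $C'\to E_2$. So the composite $C'\to C\to E_1[1]$ is nonzero, and hence an isomorphism. This forces $E_1\to E_2$ to vanish.
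\end{proof}

Fix a very general $t$. We apply the lemma three times.
\begin{itemize}
\item For a point $Q_t\to I$ of $\cH_t$, the cone is stable of class $v'$, with phase between $\phi(I)$ and $\phi(Q_t)+1$.
\item For $G$ stable of that class and phase, the cone of any nonzero map $G\to Q_t[1]$ is $I[1]$, with $I$ stable of class $u$.
\item We have $\Hom(Q_t,G)=0$, because by \eqref{eq:squares} there is no stable object of class $v'-s$.
\end{itemize}
The last point, the phases and Serre duality show that $\RHom(G,Q_t)$ is concentrated in degree $1$. By \eqref{eq:mass}, the condition $\sigma_t$ is $v'$-generic, so $X=M_{\sigma_t}(v')$ is projective of $K3^{[n]}$ type.

The first two constructions work in families and are mutually inverse. They identify $\cH_t$ with the bundle of lines in the twisted vector bundle $\Ext^1(G,Q_t)$ on $X$. By Serre duality, $\cW_t[1]=\Ext^1(\cG,Q_t)^\vee$. Evaluation on the universal extension class makes this the middle term of the Euler sequence.

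The stability and vanishing statements just proved are open conditions on schemes proper over $T$. So they hold over a nonempty open subset of $T$, and hence on the geometric generic fibre. This proves (b) and (c).\qed

\section{Proof of categorical \texorpdfstring{$\chi$}{chi}-independence}\label{sec:proof}
\subsection{One-dimensional sheaves}
\begin{theorem}\label{thm:rankzero}
Given $n$ and $c$, there is an integer $N$ with the following property. In the situation $(*)$, suppose that $S$ has Picard rank at least $5$, that $d\geq2$ and that $\gcd(w,d)=1$. Let $(A,E)$ be an $N$-faithful pair on $\FM$. Assume that $A$ is $c$-bounded, that $\HH_*(A)\neq0$, and that $E\in D^{[-c,c]}$ has weight $w$. Then $\Perf(A)$ is deformation equivalent to $\Db(S^{[n]})$.
\end{theorem}
\begin{proof}
We write $O(1)$ for constants depending only on $n$ and $c$. We take $N$ large compared with all of them.

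\emph{Step 1: the deformation.} By Theorem~\ref{thm:ff}, we can choose $j$ with $k>L^2$ such that, for $E_1=\Phi_jE$, the pair $(A,E_1)$ is $N$-faithful and $\RHom(E_1,E_1\otimes\cW)\in D^{>N}$. By \eqref{eq:amplPhi}, the degrees of $E_1$ are $O(1)$. By \eqref{eq:k}, $\gcd(k,d)=1$. Let $\cX$ be given by Proposition~\ref{prop:smoothing}, and let $(\cT,\pi,\Phi)$ be given by Proposition~\ref{prop:def}.

Let $V$ be a sum of very negative line bundles which generates $\Perf(\cX)$. Then $\pi V$ generates $\cT$. By Serre vanishing, the degrees of $\RHom(V_0,E_1)$ are $O(1)$. By \eqref{eq:field}, so are the degrees of its $A$-dual $\pi V_0$.

Let $K$ be an algebraic closure of $\C((t))$. Put $G=(\pi V)_K$ and $\mathcal E=\Phi(G)\in\Db(P)$. Applying \eqref{eq:field} on the special fibre, and then Nakayama's lemma, we find:
\begin{enumerate}[(1)]
\item the degrees of $\REnd(G)$ and of $\mathcal E$ are $O(1)$;
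\item $\Ext^i(G,G)\cong\Ext^i(\mathcal E,\mathcal E)$ and $\Ext^i(\mathcal E,\mathcal E\otimes\cJ)=0$ for $i\leq N-O(1)$.
\end{enumerate}
Moreover $G\neq0$, because $\HH_*(\cT)$ is a nonzero projective $R$-module.

\emph{Step 2: descent to $X$.} Let $\epsilon\in H^1(\Omega_{P/X})$ be the class of the Euler sequence. We choose its sign so that it restricts to the Atiyah class of $\cO(1)$ on each fibre. By (2), the relative Atiyah class of $\mathcal E$ has the form
\[
 \mathrm{at}(\mathcal E)=\epsilon\circ\psi,\qquad\psi\in\End(\mathcal E)=\End(G).
\]
Let $f\in\Ext^i(G,G)$. By naturality of the Atiyah class, $\epsilon\circ[\psi,f]=0$. By (1) and (2), it follows that $[\psi,f]=0$. So the generalised eigenspaces of $\psi$ give a completely orthogonal decomposition $G=\bigoplus_\lambda G_\lambda$. Put $\mathcal E_\lambda=\Phi(G_\lambda)$.

Let $\mathcal F$ be a cohomology sheaf of the restriction of $\mathcal E_\lambda$ to a fibre $\PP^m$ of $P\to X$. It satisfies $\mathrm{at}(\mathcal F)=\epsilon\circ\psi$. Its pullback to $\mathbf A^{m+1}\setminus0$ therefore admits a connection, so $\mathcal F$ is locally free.

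Restrict $\mathcal F$ to a line, and write the restriction as $\bigoplus_a\cO(a)^{r_a}$. Pair the identity above with the projector onto $\cO(a)^{r_a}$. Since $\psi$ is block triangular with the single eigenvalue $\lambda$, we obtain $ar_a=\lambda r_a$. So if $\mathcal F\neq0$, then $\lambda\in\Z$ and $\mathcal F(-\lambda)$ is trivial on every line. Hence $\mathcal F(-\lambda)$ is trivial \cite[Chapter~I, Theorem~3.2.1]{OSS}.

Thus $\mathcal E_\lambda$ lies in the subcategory $\Db(X,\alpha^\lambda)\subset\Db(P)$ of objects which are fibrewise generated by $\cO(\lambda)$ \cite{Ber}. Here $\alpha$ is the Brauer class of $P$, with the appropriate sign. Since $\dim X=2n$, statement (1) shows that the degrees of $\REnd(\mathcal E_\lambda)$ are $O(1)$. By (2), $\REnd(G_\lambda)\cong\REnd(\mathcal E_\lambda)$ in all degrees.

The smooth and proper category $\langle G_\lambda\rangle$ is therefore an admissible subcategory of $\Db(X,\alpha^\lambda)$. The latter is connected and its Serre functor is a shift. Hence
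\[
 \langle G_\lambda\rangle=\Db(X,\alpha^\lambda)\qquad\text{whenever }G_\lambda\neq0 .
\]
In particular, each nonzero $\mathcal E_\lambda$ has full support.

\emph{Step 3: only one eigenvalue occurs.} Since $d\geq2$, the general curve in $|L|$ is smooth and connected, of genus $n$. Over such curves, $\cH$ is a $\PP^{k-n}$-bundle over the relative Picard scheme. Let $\gamma\colon\PP^1\to\cH$ be a line in one of its fibres. By Lemma~\ref{lem:sheaf}, $\cP_F$ restricts to $\gamma$ as a line bundle, of a degree $b$ independent of the sheaf on that curve. So $R\Gamma(\gamma^*(-)\otimes\cO(-b-1))$ vanishes on the image of $\Phi_j$.

The curve $\gamma$ is free, so it deforms to a nonconstant free rational curve $\gamma_K$ on $P$. As $X$ is not uniruled, $\gamma_K$ lies in a fibre of $P\to X$, where it has some degree $b'>0$. By Nakayama's lemma, $R\Gamma(\gamma_K^*\mathcal E\otimes\cO(-b-1))=0$. Hence $\lambda b'=b$ for every eigenvalue $\lambda$.

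We have shown that $\cT_K\simeq\Db(X,\alpha^\lambda)$ for a single $\lambda$. The category $\cT$ descends to a finitely generated $\C$-subalgebra $R'\subset R$. The pair $(X,\alpha)$ and the equivalence descend to a finitely generated $R'$-subalgebra of $K$. Specialising at a closed point of the latter, we see that $\Perf(A)$ and a twisted derived category of $K3^{[n]}$ type are fibres of one family over $\Spec R'$. We conclude by Lemma~\ref{lem:twisted}.
\end{proof}

\subsection{Reduction to rank zero}
\begin{proposition}\label{prop:reduction}
Let $\cS\to T$ be a smooth projective family of K3 surfaces over a smooth connected variety. Let $h$ be a relative polarisation, and let $v=dv_0$ be a relative Mukai vector of positive rank and positive square. Suppose that $h$ is $v$-generic on one fibre, and that the local period maps to the period domain of $\langle h,c_1(v)\rangle^\perp$ are open. Then the Gieseker stack of some fibre is isomorphic, compatibly with weights, to a stack as in $(*)$ on a surface of Picard rank $5$, with the same $d$ and $n$.
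\end{proposition}
\begin{proof}
\emph{Step 1: a generic central charge.} Near the given fibre, choose a fibre $S_0$ of Picard rank $4$ on which $h$ is still generic. Put $\Gamma_0=\Gamma_{S_0}$. For a lattice $\Gamma$ containing $v$, consider the following condition on a central charge $Z$:
\begin{equation}\label{eq:G}
 \text{no }a\in\Gamma\setminus\Q v\text{ with }a^2\geq-2\text{ satisfies }Z(a)\in[0,1]\cdot Z(v).
\end{equation}
It is open and dense, and it implies $v$-genericity. By (S2), there is a rational stability condition $\sigma^0$ of large volume on $S_0$ which satisfies \eqref{eq:G} and whose moduli stack is the Gieseker stack.

Replace $T$ by a smooth variety through $S_0$ over which all of $\NS(S_0)$ extends, with open period map to the domain of $\Gamma_0^\perp$. The $\sigma^0$-semistable objects and the Gieseker semistable sheaves form two open substacks of the stack of complexes. Both are universally closed over $T$, and they agree on $S_0$. After shrinking $T$, they agree everywhere.

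Using the action of $\mathrm{GL}_2^+(\mathbf R)$, write central charges as $Z=(\rho,-)+\mathrm i(\ell,-)$, where
\[
 \rho,\ell\in\Gamma_{0,\mathbf R},\qquad(\rho,\ell)=(\ell,v)=0,\qquad(\rho,v)=\ell^2=1,\qquad\rho^2>0 .
\]
Let $\cU$ be a compact connected neighbourhood of $\sigma^0$ in the set of such pairs, on which \eqref{eq:G} holds for $\Gamma_0$. Put $C=2+\max_\cU(1/\rho^2)$. Let $\Sigma$ be the set of $a\in\Gamma_0\setminus\Q v$ with $a^2\geq-2$ which, for some $(\rho,\ell)\in\cU$, satisfy one of the following:
\begin{itemize}
\item $|(a,\rho)|\leq1$ and $|(a,\ell)|\leq C$;
\item $a$ is orthogonal to $\ell$ and to some point of the segment $[\rho,v]$.
\end{itemize}
In both cases $a$ has bounded projection to a positive plane in a compact family. So $\Sigma$ is finite.

\emph{Step 2: an isotropic class.} Write $v=(v_1,c_1,v_2)$ and put $\ell_0=(v_1,0,-v_2)/\gcd(v_1,v_2)$. Then $\ell_0\in v^\perp$ and $(\ell_0,\Gamma_0)=\Z$. Choose $\ell_1\in\Gamma_0\cap v^\perp$ whose direction is that of $\ell$ at an interior point of $\cU$. We require that $\ell_1$ is not proportional to $\ell_0$, and is orthogonal to no element of $\Sigma$. For $m$ sufficiently large and divisible, the vector $\ell'=\ell_0+m\ell_1$ satisfies
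\begin{equation}\label{eq:ell}
 (\ell',\Gamma_0)=\Z,\qquad\lambda:=\ell'^2>C,\qquad|(a,\ell')|>C\quad\text{for all }a\in\Sigma .
\end{equation}
Moreover, $(\rho,\ell'/\sqrt\lambda)\in\cU$ for some rational $\rho$.

The lattice $\Gamma_0^\perp$ has signature $(2,16)$ and its discriminant group has at most four generators. So it contains a hyperbolic plane \cite{Nik}. In this plane choose a primitive $\xi$ with $\xi^2=-\lambda$. The image of $T$ in the arithmetic quotient of the period domain contains a Zariski open set. It therefore meets all but finitely many of the Heegner divisors $\xi^\perp$ in a dense subset. So for a suitable $m$, some fibre has algebraic Mukai lattice
\[
 \Gamma_1=\Gamma_0\oplus\Z\xi .
\]
The class $e=\ell'+\xi$ satisfies $e^2=(e,v)=0$ and $(e,\Gamma_1)=\Z$.

\emph{Step 3: a path without walls.} Condition \eqref{eq:G} holds for $\Gamma_1$ on $\cU$. Indeed, if $Z(a)\in[0,1]$ and $a\notin\Gamma_0$, then $a^2\leq1/\rho^2-\lambda<-2$. We claim that it also holds for
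\[
 Z_\tau=(\rho,-)+\mathrm i(\ell'+\tau e,-),\qquad\tau\geq0 .
\]
Write $a=a'+ye$ with $a'\in\Gamma_0$ and $y\in\Z$, and put $q=(a',\ell')$. Then
\begin{equation}\label{eq:path}
 \operatorname{Im}Z_\tau(a)=(1+\tau)q+y\lambda,\qquad a^2=a'^2+2yq\leq\frac{(a,\rho)^2}{\rho^2}+\frac{q^2}{\lambda}+2yq .
\end{equation}
Suppose that $a$ violates \eqref{eq:G}. If $y=0$, then $q=0$, and $a$ violates \eqref{eq:G} at a point of $\cU$. If $y\neq0$, then $yq<0$ and $|q|\leq|y|\lambda$. So $-2\leq1/\rho^2-|yq|$, which gives $0<|q|\leq C$. Since $a'^2\geq a^2$, we have $a'\in\Sigma$. This contradicts \eqref{eq:ell}, and the claim follows.

By (S1), we obtain stability conditions $\sigma_\tau$ whose moduli stack is still the Gieseker stack. They are $e$-generic for $\tau\gg0$. To see this, let $a$ be the class of a proper stable factor of an object of class $e$. Then $(a,\rho)=0$ and $0<(1+\tau)q+y\lambda<\lambda$. This forces $q\neq0$. By \eqref{eq:path}, $a^2\leq2|q|-(1+2\tau)q^2/\lambda$, which is less than $-2$ for large $\tau$.

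By (S3), there is a K3 surface $S'$ of Picard rank $5$ on which $e$ is the class of a point. On $S'$ we have $\sigma_\tau=\sigma_{t\omega,\beta}$ up to the group action, where $t\to\infty$ as $\tau\to\infty$. We have $\NS(S')=e^\perp/e\cong\Gamma_0\cap\ell'^\perp$. Under this isomorphism $\omega$ is proportional to $\rho$. Up to a shift, $v$ becomes $(0,dH,\chi)$, with $H$ primitive and $d\mid\chi$.

By \eqref{eq:ell}, no $(-2)$-class of $\NS(S')$ is orthogonal to a point of the segment from $\omega$ to $H$. So $H$ is ample. Finally, (S2) identifies the moduli stack with a stack as in $(*)$.
\end{proof}

\subsection{The main theorems}\label{ss:proofs}
\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $\cT_0$ be the subcategory. If $d=1$, it is a nonzero admissible subcategory of the twisted derived category of $M$. So it is the whole category, and Lemma~\ref{lem:twisted} applies. Assume that $d\geq2$.

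Let $\cS\to T$ be an algebraic versal deformation of $S$ preserving the polarisation and $c_1(v)$. The relative reduced derived stack is quasi-smooth over $T$, with classical central fibre. After shrinking $T$, it is a classical stack $\FM_T$, and a flat local complete intersection over $T$.

A generator of $\cT_0$ gives a pair which is $N$-faithful for every $N$. Apply Proposition~\ref{prop:def} over $R=\widehat\cO_{T,0}$, and choose a generator $G$ of the resulting category. By Popescu's theorem, $R$ is a filtered colimit of algebras smooth over $T$. The smooth and proper algebra $\REnd(G)$, the relatively perfect complex $\Phi(G)$ and the action descend to one of them.

We obtain a connected pointed variety $T'$, smooth over $T$, with a family of pairs $(A_t,E_t)$ of weight $w$. The algebras $A_t$ form a smooth and proper family. At the base point, $\Perf(A_0)=\cT_0$ and $A_0\cong\REnd(E_0)$.

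There is a single $c$ such that every $A_t$ is $c$-bounded and every $E_t$ lies in $D^{[-c,c]}$. Let $N$ be given by Theorem~\ref{thm:rankzero}. By semicontinuity, we may shrink $T'$ so that all the pairs are $N$-faithful. All the $A_t$ have nonzero Hochschild homology. Proposition~\ref{prop:reduction} provides a point $t\in T'$ to which Theorem~\ref{thm:rankzero} applies. So $\Perf(A_t)$, and hence $\cT_0$, is deformation equivalent to $\Db(S^{[n]})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A shift, or a spherical twist in a line bundle, makes the rank of $v$ positive. These operations identify the moduli stacks and their quasi-BPS categories. By Theorem~\ref{thm:PT} and (S2), we may then assume that $\FM$ is a Gieseker stack.

Let $\cO_x$ be the skyscraper sheaf of weight $w$ at a stable point. It is completely orthogonal to the other components in Theorem~\ref{thm:PT}, so it lies in $\TT_S(v)_w$. Let $V$ be a nonzero vector bundle of weight $w$, and let $\pi V\in\TT_S(v)_w$ corepresent $\RHom(V,-)$. Then $\chi(\pi V,\cO_x)=\operatorname{rk}V\neq0$. The Euler form factors through Hochschild homology \cite{Shk}, so $\HH_0(\TT_S(v)_w)\neq0$. Now apply Theorem~\ref{thm:rigid}.
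\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HH}]
The first assertion follows from the deformation invariance of Hochschild homology. A semiorthogonal component of $\TT_S(v)_w$ is smooth and proper. By Theorem~\ref{thm:rigid}, its Hochschild homology is either zero or isomorphic to that of $S^{[n]}$. The second assertion follows by additivity.
\end{proof}

\subsection{A question on derived equivalence}
The proof of Theorem~\ref{thm:rankzero} exhibits a quasi-BPS category as a smooth and proper degeneration of $\Db(X,\alpha^\lambda)$, where $X$ is a moduli space for the primitive vector $(0,L,-k-L^2/2)$. Toda's conjecture \cite{TodaS} suggests that the special fibre is itself a twisted derived category of the Beauville--Mukai system with this vector. We do not prove this, nor the global triviality of the Serre functor expected in \cite{PT}. It is natural to ask whether the two degenerations can be compared directly, as one compares birational hyperk\"ahler manifolds.

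\end{document}
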